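\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ep}{\hfill\ensuremath{\Box}}
\numberwithin{equation}{section}

\title[Products of random matrices]{Intertwinings and universality for products of random matrices at critical depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the local singular value statistics of a product of $m$ independent $N\times N$ matrices with i.i.d.\ real or complex entries are universal when $m$ is proportional to $N$, both in the bulk and at the upper edge. This confirms a conjecture of Akemann, Burda and Kieburg for such products. The proof intertwines the product asymptotically with diffusions of fixed dimension, and then inverts the Dixon-Anderson links through their action on one-column Jack polynomials. In the bulk we assume that the entries have all moments. At the edge we show that universality holds if and only if their tails are $o(x^{-3})$.
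\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be $\mathbb R$ or $\mathbb C$, put $\beta=1$ or $\beta=2$ accordingly, and let $\xi$ be an $\F$-valued random variable with
\begin{equation}\label{eq:xi}
\E\,\xi=0,\qquad \E|\xi|^2=1,\qquad\text{and}\quad \E\,\xi^2=0\ \text{ if }\ \F=\mathbb C.
\end{equation}
We study the singular values of
\begin{equation}\label{eq:product}
Y_m=X_m\,X_{m-1}\cdots X_1,
\end{equation}
where the entries of the $N\times N$ matrices $X_1,X_2,\ldots$ are independent copies of $\xi/\sqrt N$. If $N$ is fixed and $m\to\infty$, the singular values separate at rates given by the Lyapunov exponents. If $m$ is fixed and $N\to\infty$, they repel each other like the eigenvalues of a single large random matrix. The transition occurs at the \textit{critical depth}, where $m$ is of order $N$.

\medskip

For complex Gaussian entries the singular values form a determinantal process. Its limits at critical depth were found by Akemann, Burda and Kieburg \cite{ABK1} and by Liu, Wang and Wang \cite{LWW}. There is a one-parameter family of limits in the bulk, which interpolates between the sine process and a lattice, and another one at the upper edge. In \cite{ABK2} it was conjectured, with numerical support, that these limits are universal and in particular persist for non-Gaussian factors.

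\medskip

Ahn \cite{Ah} proved universality at the edge for a large class of complex factors whose law is right unitarily invariant. The limiting line ensemble and its dynamics are studied further in \cite{AM}, \cite{Mi}. For factors with independent entries, Hanin and Nica \cite{HN} proved that $\log\|Y_mv\|$ is asymptotically Gaussian for a single vector $v$. The global distribution of the singular values is treated in \cite{HP} for Gaussian entries and in \cite{HJ} for more general ones. To our knowledge, the local statistics at critical depth have not been obtained for any non-Gaussian law of $\xi$, and in the real case not even for the Gaussian law.

\medskip

In this article we obtain them for general real and complex entries. Our starting point is the work of Ramanan and Shkolnikov \cite{RS}. They show that the Dixon-Anderson kernel, which takes the spectrum of a matrix to that of a random corner, intertwines Dyson Brownian motions of different dimensions, and they do so by testing the kernel on Jack polynomials. For Gaussian entries, links composed of Dixon-Anderson kernels likewise intertwine \eqref{eq:product} with a product of matrices of fixed size. For other entries the singular values of $Y_m$ need not form a Markov chain, but we show that the intertwining survives as $N\to\infty$. We then use Jack polynomials to pass through the links in the opposite direction, from the fixed dimension back to dimension $N$.

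\medskip

The limits are described as follows. Let $B_{pq}$, $p\le q$ in $\mathbb Z$, be independent standard Brownian motions, real for $p=q$ and $\F$-valued for $p<q$, with $\E|B_{pq}(t)|^2=t$. Define an infinite upper triangular matrix $L(t)$ by
\begin{equation}\label{eq:L}
L_{pq}(t)=B_{pq}(t),\quad p<q,\qquad L_{pp}(t)=\frac{B_{pp}(t)}{\sqrt{2\beta}}-\Big(\frac{p-1}2+\frac1{4\beta}\Big)t.
\end{equation}
For a finite interval $I$ of integers let $L_I$ be the corresponding diagonal block, and set
\begin{equation}\label{eq:r}
\mathrm dr_I=\mathrm dL_I\;r_I,\qquad r_I(0)=\Id,\qquad W_I=r_I^*\,r_I,
\end{equation}
the equation being in the sense of It\^o. We write $y_1(S)\ge y_2(S)\ge\cdots$ for the eigenvalues of a Hermitian matrix $S$, and $\Rightarrow$ for convergence of finite-dimensional distributions.

\begin{theorem}\label{main_thm}
For every $t>0$ the limits in probability
\begin{align*}
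\mathcal E_j(t)&:=\lim_{n\to\infty}\big(\log y_j(W_{(0,n]}(t))-\log n\big),\quad j\ge1,\\
\mathcal B_j(t)&:=\lim_{n\to\infty}\log y_{n+j}(W_{(-n,n]}(t)),\quad j\in\mathbb Z,
\end{align*}
exist and are finite. Suppose that $\xi$ satisfies \eqref{eq:xi} and has finite moments of all orders, and put $\kappa:=\E|\xi|^4-1-2/\beta$. Then the following hold as $N\to\infty$.

\smallskip
\noindent\textup{(a) (Edge.)} If $m/N\to t$, then
\begin{equation}\label{eq:edge}
\big(\log y_j(Y_m^*Y_m)-\log N\big)_{j\ge1}\ \Rightarrow\ (\mathcal E_j(t))_{j\ge1}.
\end{equation}
\textup{(b) (Bulk.)} Let $k\to\infty$ with $k\le(1-\delta)N$ for a fixed $\delta>0$, and put
\begin{equation}\label{eq:lambda}
\lambda:=\log\Big(1-\frac kN\Big)-\frac{\kappa\,k}{N^2}.
\end{equation}
If $m/(N-k)\to t$, then
\begin{equation}\label{eq:bulk}
\Big(\log y_{k+j}(Y_m^*Y_m)-m\lambda-\log\frac{N-k}k\Big)_{j\in\mathbb Z}\ \Rightarrow\ (\mathcal B_j(t))_{j\in\mathbb Z}.
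\end{equation}
Each of the two statements holds jointly for finitely many values of $t$.
\end{theorem}

\begin{rmk}
The limits depend on $\xi$ only through $\beta$. The fourth cumulant $\kappa$ shifts the bulk by an amount comparable to the spacing and has no other effect. Since complex Gaussian entries are allowed, for $\beta=2$ the limits are the determinantal processes of \cite{ABK1}, \cite{LWW}, up to a deterministic change of coordinates. For $\beta=1$ we do not have formulas for the correlation functions. We make no claims about the regimes $m\ll N$ and $m\gg N$, or about the smallest singular values.
\end{rmk}

\begin{rmk}
The process $W_{(0,n]}$ is a Brownian motion on positive definite matrices, up to a scalar factor (see \cite{NRW} for the real case). The logarithms of its eigenvalues follow the hyperbolic Dyson Brownian motion
\[
\mathrm dx_i=\sqrt{2/\beta}\,\mathrm dB_i+\Big(\sum_{j\ne i}\frac1{e^{x_i-x_j}-1}-\frac1\beta\Big)\mathrm dt
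\]
started from the origin. Thus $\mathcal E$ and $\mathcal B$ describe the top and the middle of this particle system. The equation is not used below.
\end{rmk}

\smallskip

At the edge we can determine the exact range of universality. A finite variance is not enough, whereas a finite third moment is.

\begin{theorem}\label{tail_thm}
Assume only \eqref{eq:xi}. Then \eqref{eq:edge} holds for all $t>0$ and all sequences $m=m(N)$ with $m/N\to t$ if and only if
\begin{equation}\label{eq:tail}
\lim_{x\to\infty}x^3\,\PP(|\xi|>x)=0.
\end{equation}
\end{theorem}

\smallskip

Section \ref{sec:DA} shows how to invert the Dixon-Anderson links. Section \ref{sec:one} analyzes the effect of one factor of the product. We prove Theorem \ref{main_thm} in Section \ref{sec:main} and Theorem \ref{tail_thm} in Section \ref{sec:tail}.

\section{Preliminaries on the Dixon-Anderson kernel}\label{sec:DA}

Throughout, ``unitary'' means orthogonal if $\F=\mathbb R$. A random Hermitian matrix is \textit{invariant} if its law is preserved by all unitary conjugations. Corners are top left corners unless stated otherwise, and $\theta:=\beta/2$.

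\begin{definition}
Let $S$ be a positive semidefinite $n\times n$ matrix and let $e_j(S)$ be the $j$-th elementary symmetric polynomial of its eigenvalues. For $1\le j\le\operatorname{rank}S$ put
\[
\varrho_j(S):=\log\frac{\bar e_j(S)}{\bar e_{j-1}(S)},\qquad\text{where}\quad \bar e_j(S):=\binom nj^{-1}e_j(S).
\]
If $0\le a<b\le n$ and the $b\times b$ corner of $S$ is positive definite, the \textup{window} $S[a,b]$ is the Schur complement of the $a\times a$ corner in the $b\times b$ corner.
\end{definition}

If the $b\times b$ corner equals $R^*R$ with $R$ upper triangular, then
\begin{equation}\label{eq:chol}
S[a,b]=R_{(a,b]}^*\,R_{(a,b]},
\end{equation}
where $R_{(a,b]}$ is the diagonal block of $R$ with indices $a+1,\ldots,b$. Conjugating by block diagonal unitary matrices shows that windows of invariant matrices are invariant.

\medskip

Let $S$ be invariant with spectrum $y$, and let $S'$ be its corner of size $n-1$. We may write $S=U^*\operatorname{diag}(y)\,U$ with a Haar distributed $U$ independent of $y$. The squared moduli of the entries in the last column of $U$ are distributed as $w_i/\sum_lw_l$, with independent $\mathrm{Gamma}(\theta)$ variables $w_i$. Cramer's rule for $((z+S)^{-1})_{nn}$ therefore gives
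\begin{equation}\label{eq:DA}
e_j(S')=\frac{\sum_iw_i\,e_j(y^{(i)})}{\sum_iw_i},\qquad 0\le j\le n-1,
\end{equation}
where $y^{(i)}$ is $y$ with $y_i$ removed. The resulting law of the spectrum of $S'$ is the Dixon-Anderson kernel \cite[Chapter 4]{Fo}. The function $\bar e_j$ is the normalized Jack polynomial of the one-column partition $(1^j)$, and $\E[\bar e_j(S')\,|\,y]=\bar e_j(S)$ is a case of the formula of Okounkov and Olshanski \cite{OO} on which \cite{RS} is based.

\medskip

The next proposition says that the ratio of two consecutive such martingales changes little along the chain of corners. It holds for every spectrum and uniformly in the dimension, so we shall need no a priori information on the singular values of $Y_m$. Recovering the \textit{extreme} eigenvalues from corners is the subject of the boundary theory in \cite{OV}, \cite{AN}, which is combined with intertwinings in \cite{BO}, \cite{AM}. The proposition also reaches the bulk.

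\begin{proposition}\label{prop:inv}
Let $S$ be an invariant positive semidefinite $n\times n$ matrix of rank at least $b$, and let $0\le a<j\le b\le n$. Then, with $C$ depending only on $\beta$,
\begin{equation}\label{eq:inv}
\E\big|\varrho_j(S)-\varrho_{j-a}(S[a,b])\big|^2\le C\Big(\frac1{b-j+1}+\frac{\mathbf 1_{\{a>0\}}}{j-a}\Big).
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} By invariance, the $b\times b$ corner is almost surely positive definite. We first assume $n>b$ and pass from $S$ to $S'$, conditionally on $y$. Put
\[
d:=n-j\ge1,\qquad p_i:=\frac{e_j(y^{(i)})}{e_j(y)},\qquad q_i:=\frac{e_{j-1}(y^{(i)})}{e_{j-1}(y)}.
\]
Then $\sum_ip_i=d$ and $\sum_iq_i=d+1$. The identity $e_l(y)=e_l(y^{(i)})+y_ie_{l-1}(y^{(i)})$ and Newton's inequality $e_je_{j-2}\le e_{j-1}^2$ for $y^{(i)}$ give $0\le p_i\le q_i\le1$. By \eqref{eq:DA},
\[
\varrho_j(S')-\varrho_j(S)=\log A-\log B,\qquad A:=\frac{\sum_iw_ip_i}{\theta d},\quad B:=\frac{\sum_iw_iq_i}{\theta(d+1)}.
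\]
We have $\E A=\E B=1$. Since $\sum_ip_i^2\le\sum_iq_i^2\le d+1$, the $L^4$ norms of $A-1$ and $B-1$ are at most $Cd^{-1/2}$. Moreover,
\[
\sum_i\Big|\frac{p_i}d-\frac{q_i}{d+1}\Big|\le\sum_i\frac{p_i}{d(d+1)}+\sum_i\frac{q_i-p_i}{d+1}=\frac2{d+1},
\]
so the $L^4$ norm of $A-B$ is at most $C/d$.

\medskip

For $s\ge0$, concavity of the logarithm yields
\[
\E\,e^{-s\theta dA}=\prod_i(1+sp_i)^{-\theta}\le(1+s)^{-\theta d}.
\]
Hence the negative moments of $\theta dA$ are at most those of a $\mathrm{Gamma}(\theta d)$ variable, and similarly for $B$ with $d+1$ in place of $d$. In particular, $1/A$ and $1/B$ are bounded in $L^4$ if $\theta d\ge8$, and $\log A$ and $\log B$ are bounded in $L^2$ for the finitely many other values of $d$. By the mean value theorem,
\[
|\log A-\log B-(A-B)|\le|A-B|\Big(\frac{|A-1|}A+\frac{|B-1|}B\Big).
\]
H\"older's inequality now gives, for all $d\ge1$,
\begin{equation}\label{eq:onestep}
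|\E(\log A-\log B)|\le Cd^{-3/2},\qquad \E(\log A-\log B)^2\le Cd^{-2}.
\end{equation}

\smallskip

Each corner is invariant conditionally on the spectra of the larger corners. We can thus apply \eqref{eq:onestep} successively for $d=n-j,\ldots,b-j+1$. The total increment is the sum of a martingale with variance at most $C/(b-j+1)$ and a predictable term bounded by $C(b-j+1)^{-1/2}$. This proves \eqref{eq:inv} for $a=0$.

\medskip

For $a>0$ let $T=S[0,b]$. The matrix $T^{-1}$ is invariant, and $S[a,b]^{-1}$ is its bottom right corner of size $b-a$. Furthermore,
\[
\varrho_j(T)=-\varrho_{b+1-j}(T^{-1}),\qquad \varrho_{j-a}(S[a,b])=-\varrho_{b+1-j}(S[a,b]^{-1}).
\]
The case already proved, with $(b,b-a,b+1-j)$ in place of $(n,b,j)$, bounds the mean square difference of these two quantities by $C/(j-a)$. \ep

\medskip

We also need to recover eigenvalues from ratios of coefficients.

\begin{lemma}\label{lem:roots}
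Let $S_N$ be deterministic positive semidefinite matrices of arbitrary sizes. Let either $k=0$ and $\mathbb J=\{1,2,\ldots\}$, or $k=k(N)\to\infty$ and $\mathbb J=\mathbb Z$. Suppose that
\[
\frac{e_{k+j}(S_N)}{e_{k+j-1}(S_N)}\longrightarrow u_j\in(0,\infty),\qquad j\in\mathbb J,
\]
where $ju_j\to0$ as $j\to\infty$ and, if $\mathbb J=\mathbb Z$, $|j|/u_j\to0$ as $j\to-\infty$. Then for each $j\in\mathbb J$ the eigenvalue $y_{k+j}(S_N)$ converges to a number in $(0,\infty)$ that depends only on $j$ and the sequence $u$.
\end{lemma}

\noindent\textbf{Proof.} Write $y_i=y_i(S_N)$, $e_i=e_i(S_N)$ and
\[
f_N(z):=\frac{z^{-k}}{e_k}\prod_i(1+zy_i)=\sum_j\frac{e_{k+j}}{e_k}\,z^j.
\]
The ratios $e_i/e_{i-1}$ are non-increasing in $i$. Hence on any compact subset of $\mathbb C\setminus\{0\}$ the terms of this sum are eventually dominated by a fixed two-sided geometric sequence. It follows that $f_N$ converges locally uniformly to a Laurent series $f$ determined by $u$, in which all powers $z^j$, $j\ge0$, have positive coefficients.

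\medskip

For $x$ outside a discrete subset of $(0,\infty)$, the function $f$ has no zeros on the circle $|z|=1/x$. Let $\nu(x)$ be its winding number along this circle. By the argument principle,
\[
\#\{i:y_i>x\}-k=\nu(x)\quad\text{for all large }N.
\]
Thus $y_{k+j}\to\sup\{x:\nu(x)\ge j\}$. It remains to show that $\nu(0+)=\infty$, and that $\nu(\infty)$ is $0$ if $k=0$ and $-\infty$ if $k\to\infty$.

\medskip

Suppose that $\nu\le l$ for some integer $l\ge0$. Then $y_{k+l+1}\to0$. With $\gamma_N:=\sum_{i>k+l}y_i$ we get, for fixed $z\ge1$,
\[
\frac{zf_N'(z)}{f_N(z)}=\Big(\sum_{i\le k+l}\frac{zy_i}{1+zy_i}-k\Big)+(1+o(1))\,\gamma_Nz.
\]
The expression in the large parentheses increases with $z$ and is at most $l$. Comparing $z=1$ with $z=2$ shows that $\gamma_N$ is bounded. If $\gamma$ is a limit point, then $zf'(z)/f(z)-\gamma z$ is bounded on $[1,\infty)$, and so $\log f(z)=\gamma z+O(\log z)$ as $z\to\infty$. The positivity of the coefficients of $f$ excludes $\gamma=0$. The condition $ju_j\to0$ gives $\log f(z)=o(z)$, which excludes $\gamma>0$. Hence $\nu(0+)=\infty$.

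\medskip

If $k=0$, then $f$ is entire with $f(0)=1$, so $\nu(\infty)=0$. If $k\to\infty$, we apply the previous paragraph to the reciprocals of the non-zero eigenvalues, with $\operatorname{rank}S_N-k$ in place of $k$. This replaces $f(z)$ by $f(1/z)$ and gives $\nu(\infty)=-\infty$. \ep

\section{Windows of a single factor}\label{sec:one}

In this section $\xi$ has all moments and $X$ is distributed as $X_1$. An event is \textit{overwhelming} if its complement has probability $O(N^{-D})$ for every $D$. We write $\zeta\prec\phi$ or $\zeta=O_\prec(\phi)$ if $\{\|\zeta\|\le N^\epsilon\phi\}$ is overwhelming for every $\epsilon>0$. The estimates are uniform in the indices and in the deterministic isometries and unit vectors involved, and they depend on $\xi$ only through upper bounds on its moments. Each moment of each quantity below is at most a power of $N$, so the estimates pass to expectations and $L^p$ norms.

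\medskip

We use three standard facts (see, e.g., \cite{BEKYY}). The event $\{\|X\|\le3\}$ is overwhelming. If $x^*$ is a row of $X$, and the vector $u$ and the matrix $M$ are independent of $x$, then
\begin{equation}\label{eq:LD}
u^*x\prec N^{-1/2}\|u\|,\qquad x^*Mx-N^{-1}\tr M\prec N^{-1/2}\|M\|.
\end{equation}
The next lemma is of a familiar type. Its proof combines the net argument of \cite{LPRT} with the row removal method of \cite{BS}.

\begin{lemma}\label{lem:iso}
Fix $\delta>0$. Let $Q$ be a deterministic $N\times n$ isometry with $c:=n/N\le1-\delta$, and put $A=XQ$ and $\Pi=QQ^*$. For some constant $C$, the event $\{C^{-1}\le A^*A\le C\}$ is overwhelming. On this event set
\[
H:=Q(A^*A)^{-1}A^*,\qquad G:=HH^*=Q(A^*A)^{-1}Q^*,
\]
and set $H=G=0$ otherwise. Let $P$ be the projection onto the orthogonal complement of the range of $A$. Then, for deterministic unit vectors $u,w$, each of
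\begin{equation}\label{eq:iso}
P_{ii}-(1-c),\qquad u^*Hw,\qquad u^*Gw-\frac{u^*\Pi w}{1-c},\qquad \E\,u^*G^2w-\frac{u^*\Pi w}{(1-c)^3}
\end{equation}
is $O_\prec(N^{-1/2})$.
\end{lemma}

\noindent\textbf{Proof. Step 1.} We bound $\|Xv\|$ from below for unit vectors $v$ in the range of $Q$, on the event $\{\|X\|\le3\}$. For each fixed unit vector, the Paley-Zygmund and Chernoff inequalities give $\PP(\|Xv\|\le c_1)\le e^{-c_1N}$ with a constant $c_1>0$. If $\gamma>0$ is small, a union bound over a net shows that, outside an exponentially small event, $\|Xv\|\ge c_1/2$ for all unit vectors within distance $\gamma$ of a vector with at most $\gamma N$ non-zero coordinates.

\medskip

For any other unit vector $v$, the coordinates of modulus at most $(\gamma N)^{-1/2}$ form a vector of norm at least $\gamma$. The central limit theorem for their contribution shows that $\PP(\sqrt N|(Xv)_i|\le\epsilon)\le C\epsilon^\beta$ for each fixed $\epsilon>0$ and all large $N$, uniformly in $v$, with $C$ independent of $\epsilon$. If $\|Xv\|\le4\epsilon$, then $\sqrt N|(Xv)_i|\le4\epsilon\sqrt{2/\delta}$ for all but $\delta N/2$ indices $i$. This has probability at most $2^N(C\epsilon)^{\beta(1-\delta/2)N}$. Those of the vectors under consideration that lie in the range of $Q$ have an $\epsilon$-net of cardinality at most $(3/\epsilon)^{\beta(1-\delta)N}$. For small $\epsilon$, a union bound gives $\|Xv\|\ge\epsilon$ for all of them. The same proof works when one row of $X$ is deleted.

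\medskip

\noindent\textbf{Step 2.} Let $x_i^*$ be the rows of $A$. They are independent and centered, satisfy \eqref{eq:LD}, and have $\E\,x_ix_i^*=\Id/N$. Put $\Gamma=(A^*A+N^{-10})^{-1}$, and define $\Gamma_i$ in the same way with the $i$-th row deleted. By Step 1 these matrices are $O_\prec(1)$, and we may replace $(A^*A)^{-1}$ by $\Gamma$ in \eqref{eq:iso}. With $\pi_i:=(1+x_i^*\Gamma_ix_i)^{-1}=1-x_i^*\Gamma x_i$ we have
\begin{equation}\label{eq:SM}
\Gamma x_i=\pi_i\Gamma_ix_i,\qquad \Gamma=\Gamma_i-\pi_i\Gamma_ix_ix_i^*\Gamma_i.
\end{equation}
For the rest of the proof, $\approx$ denotes equality up to $O_\prec(N^{-1/2})$. By \eqref{eq:LD} and \eqref{eq:SM}, $\pi_i\approx(1+N^{-1}\tr\Gamma)^{-1}$, which does not depend on $i$. The average of the $1-\pi_i$ is $N^{-1}\tr\Gamma A^*A\approx c$. Hence $P_{ii}\approx\pi_i\approx1-c$.

\medskip

For unit vectors $u,w\in\F^n$, \eqref{eq:SM} gives $u^*(\Gamma-\Gamma_i)w\prec N^{-1}$. Burkholder's inequality for the martingale that reveals the rows one by one yields $u^*\Gamma w\approx\E\,u^*\Gamma w$. Also,
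\[
u^*w\approx\E\,u^*A^*A\Gamma w=\sum_i\E\,\pi_i(u^*x_i)(x_i^*\Gamma_iw)\approx(1-c)\,\E\,u^*\Gamma w.
\]
This proves the estimate on $G$.

\medskip

Now let $w\in\F^N$ be a unit vector, and put $z=A^*w=\sum_iw_ix_i$ and $z^{(i)}=z-w_ix_i$. Then $z^{(i)}\prec1$ and
\[
u^*\Gamma z-u^*\Gamma_iz^{(i)}=\pi_i\,(u^*\Gamma_ix_i)\big(w_i-x_i^*\Gamma_iz^{(i)}\big)\prec N^{-1/2}\big(|w_i|+N^{-1/2}\big).
\]
Burkholder's inequality gives $u^*\Gamma z\approx\E\,u^*\Gamma z$. Since $\E\,u^*\Gamma_ix_i=0$,
\[
\E\,u^*\Gamma z=\sum_iw_i\,\E\big[(\pi_i-1+c)\,u^*\Gamma_ix_i\big]\prec N^{-1}\sum_i|w_i|\le N^{-1/2}.
\]
This proves the estimate on $H$.

\medskip

Finally, the numbers $x_i^*\Gamma^2x_i=\pi_i^2\,x_i^*\Gamma_i^2x_i$ agree with each other up to $O_\prec(N^{-1/2})$, and their average is $\approx N^{-1}\tr\Gamma\approx c/(1-c)$. For unit vectors $u,w\in\F^n$, \eqref{eq:SM} gives
\[
u^*\Gamma w\approx\sum_i(u^*x_i)(x_i^*\Gamma^2w)=\sum_i(u^*x_i)\big(\pi_i\,x_i^*\Gamma_i^2w-(x_i^*\Gamma^2x_i)\,x_i^*\Gamma_iw\big).
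\]
We take expectations and use $u^*(\Gamma^2-\Gamma_i^2)w\prec N^{-1}$ to get
\[
\frac{u^*w}{1-c}\approx(1-c)\,\E\,u^*\Gamma^2w-\frac{c\,u^*w}{(1-c)^2},
\]
which is the last estimate. \ep

\medskip

We now fix $K\ge1$ and take $a\ge0$ with $b:=a+K\le(1-\delta)N$. From here on $c:=a/N$ and $\psi:=N^{-0.49}$. We split an $N\times b$ isometry as $Q=(Q^\circ,V)$, where $V$ consists of the last $K$ columns and has rows $V_1,\ldots,V_N$. The symbols $\Pi,H,G,P$ refer to $Q^\circ$, so that $\Pi=H=G=0$ and $P=\Id$ if $a=0$. We call $Q$ \textit{delocalized} if
\begin{equation}\label{eq:deloc}
\max_j\|V_j\|\le\psi,\qquad \Big\|\sum_jV_j\Big\|\le\sqrt N\psi,\qquad \max_j|\Pi_{jj}-c|\le\psi.
\end{equation}
The object of interest is the $K\times K$ matrix
\begin{equation}\label{eq:Z}
Z=Z(X):=V^*X^*PXV.
\end{equation}
It always satisfies $\|Z\|\le\|X\|^2$, and it equals $(Q^*X^*XQ)[a,b]$ when $XQ$ has full rank.

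\begin{proposition}\label{prop:one}
\textup{(i)} For every deterministic $Q$ we have $Z-(1-c)\Id\prec N^{-1/2}$. On an overwhelming event $XQ$ has full rank and the isometry in its QR decomposition is delocalized.

\smallskip
\noindent\textup{(ii)} Uniformly over delocalized $Q$, and for each fixed Hermitian $K\times K$ matrix $M$ over $\F$,
\begin{align}
\E Z&=(1-c)\Big(1-\frac{\kappa c}N\Big)\Id+O(N^{-4/3}),\label{eq:mean}\\
\E\big(\tr M(Z-(1-c)\Id)\big)^2&=\frac{2(1-c)}{\beta N}\,\tr M^2+O(N^{-4/3}).\label{eq:var}
\end{align}
\end{proposition}

\noindent\textbf{Proof. Step 1.} We work on the overwhelming events of Lemma \ref{lem:iso} for $Q^\circ$ and $Q$, and write $\widehat H,\widehat G$ for the matrices belonging to $Q$. Put
\[
\widetilde V:=V-HXV,\qquad \Omega:=X\widetilde V=PXV,
\]
so that $Z=\Omega^*\Omega$. The range of $Q$ is the direct sum of the ranges of $Q^\circ$ and $\widetilde V$, and their images under $X$ are orthogonal. Hence $\widehat G=G+\widetilde VZ^{-1}\widetilde V^*$ and $\widehat H=H+\widetilde VZ^{-1}\Omega^*$. Since $V^*H=0$ and $V^*\widetilde V=\Id$, we obtain
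\[
Z^{-1}=V^*\widehat GV,\qquad \widetilde V=\widehat GVZ,\qquad \Omega=\widehat H^*VZ.
\]
By Lemma \ref{lem:iso}, for a deterministic unit vector $u$ each of
\begin{equation}\label{eq:iso2}
Z-(1-c)\Id,\qquad u^*(\widetilde V-V),\qquad u^*\Omega,\qquad \E\,\widetilde V^*\widetilde V-(1-c)^{-1}\Id
\end{equation}
is $O_\prec(N^{-1/2})$. In the isometry of the QR decomposition of $XQ$, the projection onto the first $a$ columns is $\Id-P$. The last $K$ columns are $\Omega\tau^{-1}$, where $\tau^*\tau=Z$. Taking for $u$ the coordinate vectors and $N^{-1/2}(1,\ldots,1)$ proves (i).

\medskip

Assume from now on that $Q$ is delocalized. Denote the rows of $\widetilde V$ and $\Omega$ by $\alpha_j$ and $\omega_i$, and put $p_i=P_{ii}$, $g_j=G_{jj}$, $h_{ji}=H_{ji}$. By \eqref{eq:iso}, \eqref{eq:deloc} and \eqref{eq:iso2},
\begin{equation}\label{eq:sizes}
\alpha_j,\ \ \omega_i,\ \ h_{ji},\ \ p_i-(1-c),\ \ g_j-\frac c{1-c}\ \prec\ \psi,\qquad \sum_j\alpha_j,\ \ \sum_i\omega_i\ \prec\ \sqrt N\psi.
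\end{equation}

\smallskip

\noindent\textbf{Step 2.} Let $X'$ arise from $X$ by adding a small $s\in\F\setminus\{0\}$ to the entry $(i,j)$. We compute $D_{ij}(s):=Z(X')-Z(X)$. For $\phi\in\F^K$, the number $\phi^*Z(X')\phi$ is the minimum of $\|X'(\widetilde V\phi+Hz)\|^2$ over $z$ in the range of $\Id-P$. For such $z$ we have $XHz=z$ and $z\perp\Omega\phi$. The function to be minimized is therefore
\[
\phi^*Z\phi+\|z\|^2+(v+\Lambda z)^*\,\Sigma\,(v+\Lambda z),
\]
where
\[
v=\binom{\omega_i\phi}{\alpha_j\phi},\quad \Lambda z=\binom{z_i}{(Hz)_j},\quad \Sigma=\begin{pmatrix}0&s\\ \bar s&|s|^2\end{pmatrix},\quad \Lambda\Lambda^*=\begin{pmatrix}1-p_i&\bar h_{ji}\\ h_{ji}&g_j\end{pmatrix}.
\]
The minimum equals $\phi^*Z\phi+v^*(\Sigma^{-1}+\Lambda\Lambda^*)^{-1}v$. With
\[
\Phi_{ij}:=p_i\,\alpha_j^*\alpha_j-g_j\,\omega_i^*\omega_i,\qquad \Psi_{ij}(s):=s\,\omega_i^*\alpha_j+\bar s\,\alpha_j^*\omega_i,
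\]
inverting the $2\times2$ matrix gives the exact formula
\begin{equation}\label{eq:exact}
D_{ij}(s)=\frac{\Psi_{ij}(s)+|s|^2\big(\Phi_{ij}+\Psi_{ij}(\bar h_{ji})\big)}{|1+sh_{ji}|^2+|s|^2p_ig_j}.
\end{equation}
For $|s|\le\psi$ we expand the denominator and use \eqref{eq:sizes}:
\begin{equation}\label{eq:taylor}
\begin{split}
D_{ij}(s)=D_{ij}^{\le2}(s)&-|s|^2\big(p_ig_j\Psi_{ij}(s)+2\re(sh_{ji})\,\Phi_{ij}\big)\\
&-|s|^4\,p_ig_j\Phi_{ij}+O_\prec(\psi^7).
\end{split}
\end{equation}
Here $D_{ij}^{\le2}$ is a polynomial of degree two in $s,\bar s$. The omitted terms are of the orders $|s|^3|h_{ji}|^2\psi^2$, $|s|^4|h_{ji}|\psi^2$ and $|s|^5\psi^2$.

\medskip

\noindent\textbf{Step 3.} Let $\xi_0$ be a standard $\F$-valued Gaussian variable. If $\xi=\xi_0$, then $XV$ is independent of $P$, so $NZ$ is a Wishart matrix with $N-a$ degrees of freedom. In this case $\kappa=0$, and \eqref{eq:mean}, \eqref{eq:var} hold without error terms.

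\medskip

For general $\xi$ we use the interpolation of Knowles and Yin \cite{KY}. For $\vartheta\in[0,1]$, let the entries of $\sqrt NX$ be independent, each distributed as $\xi$ with probability $\vartheta$ and as $\xi_0$ otherwise. Steps 1 and 2 hold uniformly in $\vartheta$. For a function $F$ of $s$ put
\[
\nabla_{ij}F:=\E'F(N^{-1/2}\xi-X_{ij})-\E'F(N^{-1/2}\xi_0-X_{ij}),
\]
where $\E'$ integrates over $\xi$ and $\xi_0$ only, taken independent of $X$. For any polynomial $f$, the product rule gives
\begin{equation}\label{eq:interp}
\frac{\mathrm d}{\mathrm d\vartheta}\,\E f(Z)=\sum_{i,j}\E\,\nabla_{ij}f(Z+D_{ij}).
\end{equation}
The shifts that occur here satisfy $|s|\le\psi$ on an overwhelming event, so \eqref{eq:taylor} applies. By \eqref{eq:xi}, $\nabla_{ij}$ annihilates polynomials of degree two. With $\kappa_3:=\E|\xi|^2\xi$ we have
\[
\nabla_{ij}(|s|^2s)=N^{-3/2}\kappa_3,\qquad \nabla_{ij}|s|^4=N^{-2}\kappa-4N^{-3/2}\re(\kappa_3\bar X_{ij}).
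\]
Therefore $J:=\sum_{i,j}\nabla_{ij}D_{ij}$ is given by
\begin{equation}\label{eq:J}
\begin{split}
J=&-\frac\kappa{N^2}\sum_{i,j}p_ig_j\Phi_{ij}-N^{-3/2}\sum_{i,j}p_ig_j\Psi_{ij}(\kappa_3)\\
&-N^{-3/2}\sum_{i,j}\big(2\re(\kappa_3h_{ji})-4p_ig_j\re(\kappa_3\bar X_{ij})\big)\Phi_{ij}+O_\prec(N^2\psi^7).
\end{split}
\end{equation}

The second sum is a combination of products of $\sum_ip_i\omega_i$, $\sum_jg_j\alpha_j$ and their adjoints. Both vectors are $O_\prec(N\psi^2)$ by \eqref{eq:sizes}, so the sum is $O_\prec(N^2\psi^4)$. Each matrix entry of the third sum is a combination of bilinear forms in $H$, $X$ or their conjugates. In each form, one vector has entries $O_\prec(1)$ and the other has entries $O_\prec(\psi^2)$. As $H,X\prec1$, the third sum is $O_\prec(N\psi^2)$. After multiplication by $N^{-3/2}$, both bounds are smaller than $N^2\psi^7=N^{-1.43}$. In the first term we replace $p_i$ by $1-c$ and $g_j$ by $c/(1-c)$, at a cost of $O_\prec(\psi^3)$. Thus
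\[
J=-\frac{\kappa c}N\Big((1-c)\,\widetilde V^*\widetilde V-\frac c{1-c}\,Z\Big)+O_\prec(N^{-1.43}).
\]
In particular $J\prec N^{-1}$, and \eqref{eq:iso2} gives $\E J=-\kappa c(1-c)N^{-1}\Id+O(N^{-4/3})$. Integrating \eqref{eq:interp} for linear $f$ proves \eqref{eq:mean}.

\medskip

For $f(Z)=(\tr M(Z-(1-c)\Id))^2$, the right-hand side of \eqref{eq:interp} is
\[
2\,\E\big[\tr M(Z-(1-c)\Id)\,\tr MJ\big]+\sum_{i,j}\E\,\nabla_{ij}(\tr MD_{ij})^2.
\]
The first term is $O_\prec(N^{-3/2})$. By \eqref{eq:exact}, $(\tr MD_{ij}(s))^2$ differs from a polynomial of degree two by $O_\prec(|s|^3\psi^4)$, so the second term is $O_\prec(N^2\psi^7)$. This proves \eqref{eq:var}. \ep

\section{Proof of Theorem \ref{main_thm}}\label{sec:main}

We treat the edge and the bulk together by setting $k=0$, and hence $\lambda=0$, at the edge. Put $N':=N-k$. Let $U$ be a Haar distributed unitary matrix, independent of the factors, and define
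\[
S_m:=e^{-m\lambda}\,U^*Y_m^*Y_mU.
\]
This matrix is invariant for every law of $\xi$, also conditionally on $Y_m$.

\medskip

\noindent\textbf{Proof of Theorem \ref{main_thm}. Step 1.} We begin with the asymptotic intertwining. Fix $I=(a_0,b_0]$, with $a_0=0$ at the edge, and put $a=k+a_0$ and $b=k+b_0$. We claim that
\begin{equation}\label{eq:window}
\big(S_{\lfloor tN'\rfloor}[a,b]\big)_{t\ge0}\longrightarrow\big(W_I(t)\big)_{t\ge0}
\end{equation}
in law, for the topology of locally uniform convergence. The claim includes that, on compact time intervals, the windows are defined with probability tending to one.

\medskip

Let $Q_0$ consist of the first $b$ columns of $U$, and define $Q_m$ and $T_m$ by the QR decompositions $X_mQ_{m-1}=Q_mT_m$, chosen measurably if the rank drops. Then $Y_mQ_0=Q_mT_m\cdots T_1$. Let $Z_m$ be the matrix \eqref{eq:Z} built from $X_m$ and $Q_{m-1}$. Write
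\[
e^{-\lambda}Z_m=\Id+\Delta_m=\tau_m^*\tau_m,
\]
with $\tau_m$ upper triangular and non-negative on the diagonal. As long as $T_1,\ldots,T_m$ are invertible, \eqref{eq:chol} gives
\begin{equation}\label{eq:rec}
S_m[a,b]=(\tau_m\cdots\tau_1)^*(\tau_m\cdots\tau_1).
\end{equation}

We apply Proposition \ref{prop:one} conditionally on the past, with $\delta/2$ in place of $\delta$. The isometry $Q_0$ has the law of the isometry in part (i) for a Gaussian $X$. By part (i) and a union bound, for each $t$ there is an overwhelming event on which all $Q_m$ with $m\le tN'$ are delocalized and all $T_m$ with $m\le tN'$ are invertible. The choice \eqref{eq:lambda} ensures that
\[
e^{-\lambda}\Big(1-\frac aN\Big)\Big(1-\frac{\kappa a}{N^2}\Big)=1-\frac{a_0}{N'}+O(N^{-2}).
\]
Let $\E_{m-1}$ denote the expectation given $U,X_1,\ldots,X_{m-1}$. Proposition \ref{prop:one} shows that, for all $t,\epsilon>0$ and all Hermitian $M$, the following sums tend to zero in probability:
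\begin{equation}\label{eq:three}
\begin{gathered}
\sum_{m\le tN'}\Big\|\E_{m-1}\Delta_m+\frac{a_0}{N'}\Id\Big\|,\qquad \sum_{m\le tN'}\Big|\E_{m-1}(\tr M\Delta_m)^2-\frac{2\tr M^2}{\beta N'}\Big|,\\
\sum_{m\le tN'}\E_{m-1}\big[\|\Delta_m\|^2\,\mathbf 1_{\{\|\Delta_m\|>\epsilon\}}\big].
\end{gathered}
\end{equation}

\smallskip

\noindent\textbf{Step 2.} We deduce \eqref{eq:window} from \eqref{eq:rec} and \eqref{eq:three}. For a Hermitian $\Delta$, let $\mathsf u(\Delta)$ be its strictly upper triangular part plus half of its diagonal. Then $\|\tau_m-\Id\|\le C\|\Delta_m\|$ and
\[
\tau_m-\Id=\mathsf u(\Delta_m)-\mathsf u\big(\mathsf u(\Delta_m)^*\mathsf u(\Delta_m)\big)+O\big(\|\Delta_m\|^2\wedge\|\Delta_m\|^3\big).
\]
By \eqref{eq:three}, the entries of $\mathsf u(\Delta_m)$ are asymptotically uncorrelated. Per unit of time $t$, those above the diagonal have the covariance of a standard $\F$-valued Gaussian, and those on the diagonal have variance $1/(2\beta)$. The limiting drift is therefore diagonal, with $l$-th entry
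\[
-\frac12\Big(a_0+(l-1)+\frac1{2\beta}\Big).
\]
These are the characteristics of $L_I$ in \eqref{eq:L}, with $p=a_0+l$. The last sum in \eqref{eq:three} gives the Lindeberg condition and, together with the second, controls the remainder. The martingale functional central limit theorem \cite[Section VIII.3]{JS} yields
\[
L^N(t):=\sum_{m\le tN'}(\tau_m-\Id)\longrightarrow L_I(t).
\]
The products $\tau_m\cdots\tau_1$ solve the linear equation \eqref{eq:r} driven by $L^N$. The total variation of the compensator of $L^N$ and the predictable quadratic variation of its martingale part are bounded in probability on compact intervals. Under these conditions the solutions converge along with the driving processes \cite[Theorem 5.4]{KP}. This proves \eqref{eq:window}.

\bigskip

\noindent\textbf{Step 3.} Next we construct the limits. Fix $t>0$. By \eqref{eq:window}, every $W_I(t)$ is invariant. By \eqref{eq:chol} and the triangular form of \eqref{eq:r}, $W_I(t)$ is a window of $W_{I'}(t)$ whenever $I\subset I'$. Proposition \ref{prop:inv} therefore shows that the limits
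\[
\varrho_j^{\mathcal E}(t):=\lim_{n\to\infty}\varrho_j(W_{(0,n]}(t)),\qquad \varrho_j^{\mathcal B}(t):=\lim_{n\to\infty}\varrho_{n+j}(W_{(-n,n]}(t))
\]
exist in $L^2$. Applied to windows of size one, it also shows that their $L^2$ distance to
\[
\log W_{(j-1,j]}(t)=\sqrt{2/\beta}\,B_{jj}(t)-(j-1+1/\beta)\,t
\]
is bounded uniformly in $j$. By Chebyshev's inequality and the Borel-Cantelli lemma, $\varrho_j^{\mathcal E}(t)/j$ and $\varrho_j^{\mathcal B}(t)/j$ tend to $-t$ almost surely as $|j|\to\infty$. Hence the two sequences
\begin{equation}\label{eq:u}
u_j^{\mathcal E}:=j^{-1}\exp\varrho_j^{\mathcal E}(t),\quad j\ge1,\qquad u_j^{\mathcal B}:=\exp\varrho_j^{\mathcal B}(t),\quad j\in\mathbb Z,
\end{equation}
satisfy the growth conditions of Lemma \ref{lem:roots} almost surely.

\medskip

For a matrix $S$ of size $n$ we have
\begin{equation}\label{eq:ratio}
\frac{e_i(S)}{e_{i-1}(S)}=\frac{n-i+1}i\,\exp\varrho_i(S).
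\end{equation}
Thus the ratios $e_j/e_{j-1}$ of $n^{-1}W_{(0,n]}(t)$ converge in probability to $u_j^{\mathcal E}$, and the ratios $e_{n+j}/e_{n+j-1}$ of $W_{(-n,n]}(t)$ converge in probability to $u_j^{\mathcal B}$. We apply Lemma \ref{lem:roots} along almost surely convergent subsequences. It follows that $\mathcal E_j(t)$ and $\mathcal B_j(t)$ exist, and that they are the logarithms of the numbers which the lemma associates with \eqref{eq:u}.

\bigskip

\noindent\textbf{Step 4.} It remains to return to dimension $N$. In the bulk, fix $j$ and $n>|j|$. By Step 1, the event $\{\operatorname{rank}Y_m\ge k+n\}$ has probability tending to one. Conditionally on it $S_m$ is invariant, and Proposition \ref{prop:inv} bounds the mean square of
\[
\varrho_{k+j}(S_m)-\varrho_{n+j}\big(S_m[k-n,k+n]\big)
\]
by $C/(n-|j|)$, uniformly in $N$. We let $N\to\infty$ using \eqref{eq:window}, and then $n\to\infty$ using Step 3. This gives
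\[
\big(\varrho_{k+j}(S_m)\big)_{j\in\mathbb Z}\ \Rightarrow\ \big(\varrho_j^{\mathcal B}(t)\big)_{j\in\mathbb Z}.
\]
By \eqref{eq:ratio}, the ratios $e_{k+j}/e_{k+j-1}$ of $\frac k{N-k}S_m$ converge jointly in law to $u^{\mathcal B}$. The eigenvalues are measurable functions of the sequence of these ratios. Lemma \ref{lem:roots} and Skorokhod's representation theorem now yield \eqref{eq:bulk}.

\medskip

At the edge we use the windows $S_m[0,n]$ in the same way. The ratios $e_j/e_{j-1}$ of $N^{-1}S_m$ converge jointly in law to $u^{\mathcal E}$, and \eqref{eq:edge} follows. Since \eqref{eq:window} is a convergence of processes, the argument applies to finitely many times at once. \ep

\section{The optimal tail condition at the edge}\label{sec:tail}

The exponent in \eqref{eq:tail} has a simple origin. At critical depth the product involves of the order of $N^3$ copies of $\xi$ and has norm of order $\sqrt N$. A single copy affects the norm once it is of order $N$.

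\medskip

\noindent\textbf{Proof of Theorem \ref{tail_thm}. Step 1.} Assume \eqref{eq:tail}. The moment assumption entered Section \ref{sec:main} only through \eqref{eq:three} and the invertibility of the $T_m$. We verify both for $k=a=0$ and fixed $b=K$.

\medskip

By \eqref{eq:tail}, replacing $\xi$ by $\xi':=\xi\,\mathbf 1_{\{|\xi|\le N\}}$ leaves the first $tN$ factors unchanged with probability tending to one. We make this replacement. Integrating the tail gives
\[
\E\,\xi'=o(N^{-2}),\qquad \E|\xi-\xi'|^2=o(N^{-1}),\qquad \mu_4:=\E|\xi'|^4=o(N).
\]
For a deterministic $N\times K$ isometry $V$ put $\eta(V):=\mu_4\sum_j\|V_j\|^4$. We have $Z=N^{-1}\sum_{i\le N}v_i^*v_i$, where the $v_i$ are independent copies of the row vector $v=\sum_j\xi_j'V_j$. The mean of $v$ is $o(N^{-3/2})$, and $\E\,v^*v=\Id+o(N^{-1})$. The joint fourth cumulants of $v$ are $O(\eta(V))$. Its fourth moments therefore agree with those of a standard Gaussian vector in $\F^K$ up to $O(\eta(V))+o(1)$. With $\Delta=Z-\Id$ we obtain, uniformly in $V$,
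\begin{equation}\label{eq:heavy1}
\E\Delta=o(N^{-1}),\qquad N\,\E(\tr M\Delta)^2=\frac2\beta\tr M^2+O(\eta(V))+o(1).
\end{equation}

Along any sequence with $N\to\infty$ and $\eta(V)\to0$, the vector $v$ is asymptotically Gaussian by Lyapunov's theorem. Its fourth moments converge too, so $\|v\|^4$ is uniformly integrable. Then $\sqrt N\Delta$ is asymptotically Gaussian by Lindeberg's theorem, with convergent second moments, so $N\|\Delta\|^2$ is uniformly integrable. For arbitrary $V$ we have $N\,\E\|\Delta\|^2\le C(1+\eta(V))$. Consequently, for all $\epsilon,\epsilon'>0$ there is a constant $C'$ such that, for large $N$ and all $V$,
\begin{equation}\label{eq:heavy2}
N\,\E\big[\|\Delta\|^2\,\mathbf 1_{\{\|\Delta\|>\epsilon\}}\big]\le\epsilon'+C'\eta(V).
\end{equation}

Let $\sigma$ be the first $m$ with $\|\Delta_m\|>1/2$, and put $\eta_m:=\E[\eta(Q_m)\mathbf 1_{\{m<\sigma\}}]$. For $1\le m<\sigma$ we have $Q_m=X_mQ_{m-1}\tau_m^{-1}$ and $\|\tau_m^{-1}\|^2\le2$. As $\E\|v\|^4\le C(1+\eta(V))$ and $U$ is Haar distributed,
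\[
\eta_0\le\frac{C\mu_4}N,\qquad \eta_m\le\frac{C\mu_4}N\,(1+\eta_{m-1}).
\]
Since $\mu_4=o(N)$, it follows that $\sup_m\eta_m\to0$. By \eqref{eq:heavy1} and \eqref{eq:heavy2}, the sums in \eqref{eq:three}, restricted to $m\le\sigma$, tend to zero in $L^1$. The third of them, with $\epsilon=1/2$, gives $\PP(\sigma\le tN)\to0$. This removes the restriction and shows that the $T_m$ are invertible with probability tending to one. Hence \eqref{eq:edge} holds.

\bigskip

\noindent\textbf{Step 2.} Conversely, assume \eqref{eq:edge} for all $t>0$ and all sequences with $m/N\to t$. We record three facts. First, $y_1(W)\le\tr W$ for $W=W_{(0,n]}(1)$, and the diagonal entries of this invariant matrix have the law of $W_{(0,1]}(1)$. Fatou's lemma and Jensen's inequality give
\begin{equation}\label{eq:moment}
\E\,e^{2\mathcal E_1(1)}\le\E\,W_{(0,1]}(1)^2<\infty.
\end{equation}
Second, passing to subsequences shows that $\log(\|Y_m\|^2/N)$ is asymptotically tight, uniformly in $N/4\le m\le N$. Third, the variables $|\sum_jw_j\xi_j|^2$, with $w$ ranging over unit vectors of all dimensions, have mean one and are uniformly integrable. The latter is seen by splitting $\xi$ into a centered bounded part and a centered part of small variance. These variables therefore exceed a positive constant with probability bounded away from zero.

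\medskip

For $N/3\le l\le2N/3$ write $Y_N=Y''X_lY'$. The $i$-th column of $Y''$ is the image of the $i$-th column of $X_{l+1}$ under the independent matrix $X_N\cdots X_{l+2}$. Projecting on a top right singular vector of this matrix and using the last two facts, we find a constant $c_1>0$ such that, for large $N$, the $i$-th column of $Y''$ has norm at least $c_1$ with probability at least $c_1$. The same holds, independently, for the $j$-th row of $Y'$.

\bigskip

\noindent\textbf{Step 3.} Suppose that \eqref{eq:tail} fails. Then there is a constant $c_2>0$ such that, for each fixed $x\ge1$,
\[
\PP(|\xi|>xN)\ge\varpi:=c_2\,(xN)^{-3}\quad\text{for infinitely many }N.
\]
For such $N$, use additional randomness to mark each of the $N^3$ copies of $\xi$ in $Y_N$ independently with probability exactly $\varpi$, in such a way that only copies of modulus larger than $xN$ are marked.

\medskip

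Consider the copy at position $(i,j)$ of $X_l$, where $N/3\le l\le2N/3$. Let $Y^\circ$ be the product $Y_N$ with this copy replaced by an independent one, $\xi^\circ$. Let $\mathcal A_{lij}$ be the event that the copy is marked and that all of the following hold:
\begin{itemize}
\item no other copy is marked;
\item the $i$-th column of $Y''$ and the $j$-th row of $Y'$ have norm at least $c_1$;
\item $|\xi^\circ|\le xN/2$ and $\|Y^\circ\|\le c_1^2x\sqrt N/4$.
\end{itemize}
These three conditions are independent of the mark at $(l,i,j)$. The first fails with probability at most $c_2x^{-3}$. By Step 2, they hold together with probability at least $c_1^2/2$ if $x$, and then $N$, is large. Hence $\PP(\mathcal A_{lij})\ge c_1^2\varpi/2$.

\medskip

On $\mathcal A_{lij}$ the rank one matrix $Y_N-Y^\circ$ has norm at least $c_1^2x\sqrt N/2$, so that $\|Y_N\|\ge c_1^2x\sqrt N/4$. The events $\mathcal A_{lij}$ are disjoint, and there are at least $N^3/4$ of them. Letting $N\to\infty$ along the chosen values and using \eqref{eq:edge}, we find that
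\[
\PP\big(e^{\mathcal E_1(1)}\ge c_1^4x^2/16\big)\ge\frac{c_1^2c_2}8\,x^{-3}\quad\text{for all large }x.
\]
By \eqref{eq:moment} the left-hand side is $O(x^{-4})$. This contradiction proves \eqref{eq:tail}. \ep

\begin{thebibliography}{BEKYY}

\bibitem[Ah]{Ah} A. Ahn, Extremal singular values of random matrix products and Brownian motion on $\mathrm{GL}(N,\mathbb C)$, Probab. Theory Related Fields 187 (2023).

\bibitem[ABK1]{ABK1} G. Akemann, Z. Burda, M. Kieburg, From integrable to chaotic systems: universal local statistics of Lyapunov exponents, EPL 126 (2019).

\bibitem[ABK2]{ABK2} G. Akemann, Z. Burda, M. Kieburg, Universality of local spectral statistics of products of random matrices, Phys. Rev. E 102 (2020).

\bibitem[AM]{AM} T. Assiotis, Z. S. Mirsajjadi, ISDE with logarithmic interaction and characteristic polynomials, preprint (2024).

\bibitem[AN]{AN} T. Assiotis, J. Najnudel, The boundary of the orbital beta process, Mosc. Math. J. 21 (2021).

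\bibitem[BS]{BS} Z. Bai, J. W. Silverstein, Spectral Analysis of Large Dimensional Random Matrices, 2nd ed., Springer, 2010.

\bibitem[BEKYY]{BEKYY} A. Bloemendal, L. Erd\H{o}s, A. Knowles, H.-T. Yau, J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, Electron. J. Probab. 19 (2014).

\bibitem[BO]{BO} A. Borodin, G. Olshanski, Markov processes on the path space of the Gelfand-Tsetlin graph and on its boundary, J. Funct. Anal. 263 (2012).

\bibitem[Fo]{Fo} P. J. Forrester, Log-Gases and Random Matrices, Princeton University Press, 2010.

\bibitem[HJ]{HJ} B. Hanin, T. Jiang, Global universality of singular values in products of many large random matrices, preprint (2025).

\bibitem[HN]{HN} B. Hanin, M. Nica, Products of many large random matrices and gradients in deep neural networks, Comm. Math. Phys. 376 (2020).

\bibitem[HP]{HP} B. Hanin, G. Paouris, Non-asymptotic results for singular values of Gaussian matrix products, Geom. Funct. Anal. 31 (2021).

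\bibitem[JS]{JS} J. Jacod, A. N. Shiryaev, Limit Theorems for Stochastic Processes, 2nd ed., Springer, 2003.

\bibitem[KY]{KY} A. Knowles, J. Yin, Anisotropic local laws for random matrices, Probab. Theory Related Fields 169 (2017).

\bibitem[KP]{KP} T. G. Kurtz, P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, Ann. Probab. 19 (1991).

\bibitem[LPRT]{LPRT} A. E. Litvak, A. Pajor, M. Rudelson, N. Tomczak-Jaegermann, Smallest singular value of random matrices and geometry of random polytopes, Adv. Math. 195 (2005).

\bibitem[LWW]{LWW} D.-Z. Liu, D. Wang, Y. Wang, Lyapunov exponent, universality and phase transition for products of random matrices, Comm. Math. Phys. 399 (2023).

\bibitem[Mi]{Mi} Z. S. Mirsajjadi, Infinite-particle determinantal dynamics from Brownian motion on $\mathrm{GL}_N(\mathbb C)$, arXiv:2609.35383.

\bibitem[NRW]{NRW} J. R. Norris, L. C. G. Rogers, D. Williams, Brownian motions of ellipsoids, Trans. Amer. Math. Soc. 294 (1986).

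\bibitem[OO]{OO} A. Okounkov, G. Olshanski, Shifted Jack polynomials, binomial formula, and applications, Math. Res. Lett. 4 (1997), 69--78.

\bibitem[OV]{OV} G. Olshanski, A. Vershik, Ergodic unitarily invariant measures on the space of infinite Hermitian matrices, Amer. Math. Soc. Transl. Ser. 2, 175 (1996).

\bibitem[RS]{RS} K. Ramanan, M. Shkolnikov, Intertwinings of beta-Dyson Brownian motions of different dimensions, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018), 1152--1163.

\end{thebibliography}

\end{document}
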